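# Linear-size maximal cliques do not force sublinear transversals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bollobás, Erdős and Tuza conjectured that if every maximal independent set of an $n$-vertex graph has at least $cn$ vertices, then $o(n)$ vertices suffice to meet all maximal independent sets. We disprove this for every $c\in(0,1)$. The best previous lower bound was $\Omega(n^{1/3}/\log n)$, and ours is $\Omega(n)$. For small $c$ there are bipartite counterexamples. We also answer a question of Erdős, Gallai and Tuza: the least size of maximal cliques that forces a clique transversal of size below $(1-c)n$ is linear in $n$, with coefficient $c^{2+o(1)}$ as $c\to0$.

## 1. Introduction

We write MIS for an inclusion-maximal independent set. The clique transversal number $\tau(G)$ is the least size of a set meeting every maximal clique of $G$, or equivalently every MIS of its complement. We consider two questions from [7, 8], which together form Problem 611 in Bloom's list of Erdős problems.

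**Question A.** Fix $c\in(0,1)$. If every maximal clique of an $n$-vertex graph $G$ has at least $cn$ vertices, must $\tau(G)=o(n)$?

**Question B.** Estimate the least integer $k=k_c(n)\ge2$ such that $\tau(G)<(1-c)n$ for every $n$-vertex graph whose maximal cliques all have at least $k$ vertices.

**Previous results.** Cooper and Hollars [4] state the affirmative answer to Question A as a 1991 conjecture of Bollobás, Erdős and Tuza. They prove its MIS form for cographs and split graphs. For every $c$ they also give examples with transversal number $\Omega(n^{1/3}/\log n)$, the best lower bound known to us.

For Question B, Erdős, Gallai and Tuza [8] gave a lower bound of the form $n^{c'/\log\log n}$. They also proved that $\tau(G)\le n-\sqrt{kn}$ when all maximal cliques have more than $k$ vertices, except for the 5-cycle.

**New results.**

**Theorem 1.** For every $c\in(0,1)$ there is $\varepsilon>0$ such that, for all large $n$, there is an $n$-vertex graph in which every MIS has at least $cn$ vertices and no set of at most $\varepsilon n$ vertices meets every MIS.

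**Theorem 2.** There are absolute constants $\gamma\in(0,1)$ and $C_0$ such that, for every integer $k\ge1$, there is a bipartite graph with both sides of size $N$, where $k/\gamma\le N\le C_0k$, in which:

- every MIS has at least $\gamma N$ vertices;
- every set of at most $\gamma N$ vertices is disjoint from some MIS that meets both sides.

Thus Question A has a negative answer even for perfect graphs. The next theorem shows that the bound $n-\sqrt{kn}$ is nearly sharp for all $k$.

**Theorem 3.** For every $\delta>0$ there is $C_\delta$ such that, for all $2\le k\le n$, some $n$-vertex graph $G$ has all maximal cliques of size at least $k$ and
$$\tau(G)\ge n-C_\delta (n/k)^\delta\sqrt{kn}.$$

**Corollary 4.** For every $\delta>0$ there is $a_\delta>0$ such that, for all $c\in(0,1)$ and $n\ge2$,
$$a_\delta c^{2+\delta}n\le k_c(n)\le c^2n+3.$$

The upper bound is essentially that of [8]. The lower bound is new.

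**Method and credit.** Our first gadget resembles the *blockers* of Alon, Friedgut, Kalai and Kindler [1]. They construct many disjoint bounded-size configurations, beginning with the pairs $\{x,\bar x\}$, each of which does the required job on its own. Lemma 6 uses similar configurations, in a graph like their Hamming-distance graph, to dominate any small prescribed set while avoiding a constant fraction of the vertices. The Bollobás–Erdős–Tuza conjecture studied in [1] is a different one, about *maximum* independent sets, and we make no claim about it.

The graph of Lemma 6 is exponentially large, and most of our work reduces it to linear size. We use shrinking layers of expanders, in the spirit of Spielman's codes [11], and a variant of the induced-matching construction of Fischer et al. [6]. Theorem 3 also uses the construction of Behrend [3] and Ruzsa and Szemerédi [10].

**Conventions.** Logarithms written $\log$ are to base 2. Vertex sets $I,J$, possibly overlapping, are *anticomplete* if no edge has one end in $I$ and the other in $J$.

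We use two standard inequalities [2, 9]. A sum of $D$ independent uniform signs exceeds $t>0$ with probability at most $e^{-t^2/(2D)}$. If $F$ is a function of $N$ independent variables, each of which can change it by at most $a$, then $\Pr(F>\mathbb EF+t)\le e^{-2t^2/(Na^2)}$.

## 2. Controllers

In Sections 2–6, $q\ge4$ is a fixed power of two, and all constants may depend on $q$.

A *graph with outputs $O$* is a graph with a set $K(v)\subseteq O$ assigned to each vertex $v$. The outputs are not vertices. We say that $v$ *kills* the members of $K(v)$, and write $K(I)=\bigcup_{v\in I}K(v)$. For a vertex set $X$ and a set $B\subseteq O$, a *solution for $(X,B)$* is an MIS $I$ with $I\cap X=\emptyset$ and $B\subseteq K(I)$.

A *$(\kappa,\varepsilon)$-controller* is a graph with outputs $O$, a probability measure $\mu$ on its vertices, and vertex sets $M_1,\dots,M_q$ called *anchors*, such that:

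- **(C1)** $|K(I)|\le\kappa|O|$ for every independent set $I$.
- **(C2)** $|K(I)\cap K(J)|\le\kappa|O|$ whenever $I,J$ are anticomplete and each meets every anchor.
- **(C3)** If $\mu(X)\le\varepsilon$ and $|B|\le\varepsilon|O|$, then $(X,B)$ has a solution meeting every anchor.

The anchors and (C2) are needed only for Theorems 2 and 3. Our main construction is the following.

**Theorem 5.** There are $\varepsilon>0$ and $C$ such that, for every large power of two $Q$, there is a $(10/q,\varepsilon)$-controller with $Q$ outputs and at most $CQ$ vertices.

**Lemma 6.** For every power of two $Q\ge q$, there is a $(2/q,1/q^2)$-controller with $Q$ outputs and at most $2^Q$ vertices.

*Proof.* Put $r=Q/q$ and $O=[r]\times\mathbb Z_q$. Take disjoint cliques $M_1,\dots,M_q$, each a copy of $\mathbb Z_q^r$. Join vertices in different cliques when their Hamming distance exceeds $r/q$. A copy of $x$ kills $\{(i,x_i):i\in[r]\}$. There are $q^{r+1}\le2^Q$ vertices, and we take $\mu$ uniform.

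An independent set has at most $q$ vertices, pairwise within distance $r/q$. It therefore kills at most $2r$ outputs, which proves (C1). If $I,J$ are as in (C2), they meet each clique in the same single vertex. So $I=J$ is independent, and (C2) follows.

For (C3), let $z\in\{0,1\}^r$ indicate the first coordinates of the members of $B$. It has at most $r/q$ nonzero entries. For $x\in\mathbb Z_q^r$, let $I_x$ consist of the copy of $x+jz$ in $M_j$, for each $j\in[q]$. Each $I_x$ is an MIS that meets every anchor and kills $B$. These $q^r$ sets are disjoint and $|X|\le q^{r-1}$, so one of them avoids $X$. ∎

## 3. A layered graph

We next build a graph of linear size that tolerates forbidden vertices, provided they are sparse in each of its layers.

**Lemma 7.** Let $k\ge128$ be even and let $k$ divide $N$. There are $k/2$ partitions of $[N]$ into blocks of size $k$ with the following property. For every $B\subseteq[N]$ with $|B|\le N/k^8$, at most $|B|/4$ of the $N/2$ blocks, counted with multiplicity, contain six or more members of $B$.

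*Proof.* Cut $k/2$ independent uniformly random orderings of $[N]$ into blocks. Fix $1\le b\le N/k^8$, and put $\rho=b/N$ and $h=\lfloor b/4\rfloor+1$. For a fixed $b$-set $B$, any $h$ given blocks each contain at least six members of $B$ with probability at most $(k\rho)^{6h}$. Hence the property fails for some $b$-set with probability at most
$$\binom Nb\binom{N/2}{h}(k\rho)^{6h}\le\left[(e/\rho)^4(2e/\rho)(k\rho)^6\right]^h\le(2e^5/k^2)^h\le32^{-h}.$$
Each $h$ arises from at most four values of $b$, and $4\sum_{h\ge1}32^{-h}<1$. ∎

For a graph whose vertices are partitioned into layers $V_1,\dots,V_m$, define
$$\operatorname{wt}(X)=\sum_{j=1}^m(j+1)^{52}\frac{|X\cap V_j|}{|V_j|}.$$

**Lemma 8.** There is $\eta>0$ such that, for every large power of two $R$, there is a graph $H$ with outputs $[R]$ and layers $V_1,\dots,V_m$, where $m\le\log R$ and $|V_j|=O(j^{20}2^{-j}R)$, satisfying:

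- **(H1)** The vertices that kill any given output form a clique.
- **(H2)** Every independent set kills at most $R/q$ outputs.
- **(H3)** If $|B|/R+\operatorname{wt}(X)\le\eta$, then $(X,B)$ has a solution.

*Proof.* Let $a_j$ be the least power of two that is at least $128qj^2$. Let $m$ be largest with $a_1\cdots a_m\le R$. Put $k_j=a_j$ for $j<m$, and $k_m=R/(a_1\cdots a_{m-1})$. Then $R=k_1\cdots k_m$ and $128qj^2\le k_j=O(j^4)$.

*Construction.* A *history* of length $j\in\{0,\dots,m\}$ is a sequence $h=(g_1,\dots,g_j)$ with $g_i\in[k_i/2]$. We define a set $U_h$ of $R/(k_1\cdots k_j)$ *nodes of height $j$*, starting from $U_\emptyset=[R]$. If $h$ has length $j-1<m$, apply Lemma 7 to $U_h$ with $k=k_j$, and let $U_{(h,i)}$ be the set of blocks of the $i$th partition. The *children* of a block are its elements. Nodes with different histories are regarded as distinct.

There are $R/2^j$ nodes of height $j$ in total. For each history $g$ of length $m$, the nodes whose histories are prefixes of $g$ form a rooted tree $T_g$ with leaf set $[R]$. We count a node as a descendant of itself.

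Layer $V_j$ consists of the pairs $(u,A)$, where $u$ has height $j$ and $A$ is a set of five children of $u$. Thus $|V_j|=\binom{k_j}{5}R/2^j$. The vertex $(u,A)$ kills the leaves descending from members of $A$. Distinct vertices $(u,A)$ and $(u',A')$ are adjacent if any of the following holds:

- $u=u'$;
- neither of the two histories is a prefix of the other;
- $u'$ descends from a member of $A$, or $u$ descends from a member of $A'$.

*Proof of (H1).* Suppose distinct vertices $(u,A)$ and $(u',A')$ both kill $o$, and neither of the first two conditions holds. Then $u,u'$ are distinct ancestors of $o$ in one tree, say with $u'$ lower. The child of $u$ above $o$ belongs to $A$, and $u'$ descends from it. So the third condition holds.

*Proof of (H2).* An independent set uses nodes of only one tree, and has at most one vertex per node. It kills at most $\sum_j5R/k_j\le R/q$ outputs.

*Proof of (H3).* Put $\xi_0=|B|/R$ and $\xi_j=|X\cap V_j|/|V_j|$. Call a leaf *bad* if it lies in $B$. Call any other node $u$ bad if it has at least six bad children or some $(u,A)$ lies in $X$.

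Choose a history $g$ of length $m$ uniformly. Let $\rho_j$ be the fraction of the height-$j$ nodes of $T_g$ that are bad. Let $E_j$ be the event that $\rho_i\le k_{i+1}^{-8}$ for all $0\le i<j$. This event depends only on $g_1,\dots,g_{j-1}$. Put $b_j=\mathbb E[\rho_j\mathbf 1_{E_j}]$.

At most a $k_j^5\xi_j$ fraction of all height-$j$ nodes have a vertex in $X$. Together with Lemma 7, this gives
$$b_0=\xi_0,\qquad b_j\le\tfrac12b_{j-1}+k_j^5\xi_j.$$
By Markov's inequality, $\Pr(E_j\setminus E_{j+1})\le k_{j+1}^8b_j$. So the root of $T_g$ is bad with probability at most
$$b_m+\sum_{j<m}k_{j+1}^8b_j=O\Big(\sum_{0\le i\le j\le m}(j+1)^{32}2^{i-j}(i+1)^{20}\xi_i\Big)=O\Big(\sum_{i=0}^m(i+1)^{52}\xi_i\Big).$$
For a small enough constant $\eta$, this is less than 1. Fix $g$ whose root is not bad.

Start at the root. At each visited non-leaf node $u$, choose a vertex $(u,A)$ such that $A$ contains all bad children of $u$, and then visit the children outside $A$. No visited node is bad, so this is always possible, and the chosen vertices avoid $X$. They are independent and kill every bad leaf.

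They also form a maximal independent set. Each node of $T_g$ is either visited or descends from a member of a chosen set $A$. Vertices whose nodes lie outside $T_g$ are adjacent to the vertex chosen at the root. ∎

## 4. Spreading the layers

The high layers of $H$ are small, so a small set can contain one of them entirely. We therefore place $H$ on a common ground set in many different ways.

Given maps $\varphi_s:W\to V(H)$ and a set $Y\subseteq W$, define the set of vertices *spoiled* by $Y$ as
$$\operatorname{Sp}_s(Y)=\{v:\ |\varphi_s^{-1}(v)\cap Y|\ge|\varphi_s^{-1}(v)|/q\}.$$
A vertex spoiled by none of $Y_1,\dots,Y_q$ has a preimage outside $Y_1\cup\dots\cup Y_q$.

**Lemma 9.** For every $\theta>0$ there is an integer $b$ such that the following holds for all large powers of two $R$ and all integers $S\ge(\log R)^{109}$. There are a set $W$ of size $bR$ and maps $\varphi_1,\dots,\varphi_S:W\to V(H)$ such that every $Y\subseteq W$ with $|Y|\le|W|/(2q)$ satisfies
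$$\frac1S\sum_{s=1}^S\operatorname{wt}(\operatorname{Sp}_s(Y))\le\theta.$$

*Proof.* Put $p_j=j^{-2}/\sum_{i=1}^m i^{-2}\ge1/(2j^2)$. Choose all values $\varphi_s(w)$ independently, giving each $v\in V_j$ probability $p_j/|V_j|$. The expected number of preimages of $v\in V_j$ under $\varphi_s$ is
$$t_j=p_j|W|/|V_j|=\Omega(b\,2^jj^{-22}).$$

Fix $Y$ and let $\Delta_{s,v}=|\varphi_s^{-1}(v)|-q|\varphi_s^{-1}(v)\cap Y|$. For $v\in V_j$, this has mean at least $t_j/2$ and variance at most $q^2t_j$. If $v$ is spoiled, then $\Delta_{s,v}\le0$. So the average in the lemma is at most
$$F=\frac1S\sum_s\sum_j\frac{(j+1)^{52}}{|V_j|}\sum_{v\in V_j}\frac{2|\Delta_{s,v}-\mathbb E\Delta_{s,v}|}{t_j}.$$
We have $\mathbb EF\le\sum_j2q(j+1)^{52}t_j^{-1/2}=O(b^{-1/2})$. Choose $b$ so that this is at most $\theta/2$.

Changing one value $\varphi_s(w)$ changes at most two of the $\Delta_{s,v}$, each by at most $q$. It therefore changes $F$ by at most $8q(m+1)^{54}/(S|W|)$. Since $m\le\log R$, for large $R$ we obtain
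$$\Pr(F>\theta)\le\exp\left(-\frac{\theta^2S|W|}{128q^2(m+1)^{108}}\right)<2^{-|W|}.$$
A union bound over $Y$ finishes the proof. ∎

Let $H_s$ be the graph on $W$ in which distinct $w,w'$ are adjacent when their images under $\varphi_s$ are equal or adjacent. Give it the kill sets $K_s(w)=K(\varphi_s(w))$. Then $H_s$ satisfies (H1) and (H2). Choosing one preimage of each vertex of an MIS of $H$, when these preimages exist, gives an MIS of $H_s$.

**Lemma 10.** Let $I_1,\dots,I_q,J_1,\dots,J_q\subseteq W$, where $I_j$ and $J_{j'}$ are anticomplete in $H_s$ whenever $j\ne j'$. Then
$$\sum_{j=1}^q|K_s(I_j)\cap K_s(J_j)|\le3R.$$

*Proof.* The set $E$ of vertices that lie in $I_j\cap J_j$ for at least two indices $j$ is independent.

Suppose an output $o$ is counted for at least three indices. For each such index, choose $a_j\in I_j$ and $b_j\in J_j$ killing $o$. By (H1), $a_j=b_{j'}$ whenever $j\ne j'$. Since there are at least three indices, all these vertices coincide, and so $o\in K_s(E)$.

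By (H2) there are at most $R/q$ such outputs, and they contribute at most $R$ to the sum. The other outputs contribute at most $2R$. ∎

## 5. Links and modes

The following structure lets all the graphs $H_s$ coexist without interfering.

Put $L=4q^2$ and $\Lambda=\{3q+2,\dots,L-1\}$. Let $d$ be the least power of two exceeding $4L^2\ln S$. Since $S^2e^{-d/(2L^2)}<1$, a random choice gives vectors $u_1,\dots,u_S\in\{\pm1\}^d$ with
$$|\langle u_s,u_t\rangle|\le d/L\qquad(s\ne t).$$

Let $Z=(\mathbb Z_{Ld})^d$. For $x\in Z$, define
$$\operatorname{win}_s(x)=\lfloor\langle x,u_s\rangle/d\rfloor\in\mathbb Z_L.$$
Adding $u_s$ to $x$ increases $\operatorname{win}_s(x)$ by exactly 1. Adding $iu_t$, where $t\ne s$ and $|i|\le L$, changes it by $-1$, $0$ or $1$.

A *cell* is a pair $(j,z)\in[q]\times Z$, and $j$ is its *side*. A *link* is a pair $\lambda=(s,x)\in[S]\times Z$, and $s$ is its *direction*. This link has the $q$ cells
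$$\lambda_j=(j,x+3ju_s),\qquad j\in[q],$$
and it *covers* the points $x+iu_s$ for $i\in\Lambda$. Each cell belongs to exactly one link of each direction.

A *mode* is a pair $(s,a)\in[S]\times\mathbb Z_L$. Its *active links* are the links $(s,x)$ with $\operatorname{win}_s(x)=a$. Its *active cells* are the cells of those links. Every mode has $P=|Z|/L$ active links, and every link is active in exactly one mode.

**Lemma 11.** In every mode the following hold.

1. Distinct active links share no cell and cover no common point. At most $|Z|/q$ points are covered by no active link.
2. If an active link $\lambda$ and a link $\lambda'$ cover a common point, and $\lambda'$ has an active cell, then $\lambda'=\lambda$.
3. If $\lambda,\lambda'$ cover a common point, and $\lambda_j,\lambda'_{j'}$ are active for some $j\ne j'$, then $\lambda=\lambda'$ and this link is active.

*Proof.* Let the mode be $(s,a)$. A point $y$ is covered by an active link exactly when $\operatorname{win}_s(y)-a\in\Lambda$. In that case $y$ and this value determine the link. Part 1 follows because $(3q+2)/L\le1/q$.

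Suppose a link $\nu$ covers $y$, and that $\nu_j$ is active but $\nu$ is not. Then $\nu$ has direction $t\ne s$. Writing $\nu_j=(j,z)$, we have $\operatorname{win}_s(z)=a+3j$ and $y-z=iu_t$ for some $|i|\le L$. Hence
$$\operatorname{win}_s(y)-a\in\{3j-1,3j,3j+1\}.$$
These $q$ triples are disjoint from each other and from $\Lambda$. So in parts 2 and 3 both links must be active, and they are equal by part 1. ∎

Taking $\lambda=\lambda'$ in part 3 shows that a link with two active cells is active. Applying this in the mode where a given link is active shows that two distinct cells belong to at most one common link.

## 6. Reducing the size of a controller

**Lemma 12.** Fix $\kappa,\varepsilon>0$ and an eventually nondecreasing function $f$. Suppose that for every large power of two $P$ there is a $(\kappa,\varepsilon)$-controller with $P$ outputs and at most $f(P)$ vertices. Then there is $\varepsilon^*>0$ such that, for every large power of two $Q$, there is a $(\kappa+4/q,\varepsilon^*)$-controller with $Q$ outputs and at most
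$$O(Q)+(\log Q)^{110}f\big(2^{(\log\log Q)^2}\big)$$
vertices.

*Proof.* Put $S=\lceil(\log Q)^{109}\rceil$, and take $Z$ and $P$ from Section 5. Since $d=O(\log\log Q)$, we have $|Z|\le2^{(\log\log Q)^2}$ for large $Q$. Both $P$ and $R=Q/(q|Z|)$ are powers of two tending to infinity.

Take $H$ from Lemma 8. Take $W$ and the graphs $H_s$ from Section 4, with $\theta=\varepsilon\eta/(4q)$. Let $\Gamma$ be the given controller with $P$ outputs, measure $\mu$ and kill sets $K_\Gamma$.

**Construction.** The outputs are the $Q$ triples $(j,y,o)\in[q]\times Z\times[R]$. We say that such an output is *at* $y$. There are two kinds of vertices.

The *pool* consists of a copy of $W$ in each cell. There are no edges between pool vertices on the same side. Between two cells on different sides, we put edges as follows.

- If no mode makes both cells active, join them completely.
- If they belong to a common link, of direction $s$, join $w$ in one cell to $w'$ in the other exactly when $ww'\in E(H_s)$.
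- Otherwise put no edges between them.

For each link $\lambda$, of direction $s$, the copy of $w$ in $\lambda_j$ kills all $(j,y,o)$ such that $\lambda$ covers $y$ and $o\in K_s(w)$. We say that these kills are made *through* $\lambda$.

The *selectors* consist of a copy $\Gamma_\omega$ of $\Gamma$ for each mode $\omega$. Different copies are completely joined. Identify the $P$ outputs of $\Gamma_\omega$ with the active links of $\omega$. A selector $v\in\Gamma_\omega$ *spares* the active links outside $K_\Gamma(v)$. It is adjacent to all pool vertices except those in cells of links it spares. It kills all new outputs except those at points covered by links it spares.

The $i$th anchor is the union of the $i$th anchors of all the $\Gamma_\omega$. The measure $\mu^*$ puts mass $1/2$ uniformly on the pool. It divides the other half equally among the $\Gamma_\omega$, proportionally to $\mu$ within each.

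There are $q|Z||W|=O(Q)$ pool vertices and at most $SLf(P)$ selectors. This gives the claimed size.

**Proof of (C1).** Let $I$ be independent. Its selectors lie in a single $\Gamma_\omega$. By (C1) for $\Gamma$ and Lemma 11(1), they kill at most $(\kappa+1/q)Q$ outputs.

Fix $y\in Z$ and consider the kills at $y$ made by pool vertices of $I$. If they all come from one side, at most $R$ outputs are killed.

Otherwise, consider two such kills from different sides. The two cells involved are not completely joined, so they are active in a common mode. By Lemma 11(3), the kills are made through the same link. As at least two sides occur, all the kills at $y$ are made through one link $\lambda$. Apply Lemma 10 with $I_j=J_j$ equal to the trace of $I$ on $\lambda_j$. It shows that at most $3R$ outputs at $y$ are killed.

So the pool vertices of $I$ kill at most $3R|Z|=3Q/q$ outputs, and (C1) follows.

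**Proof of (C2).** Let $I,J$ be anticomplete sets, each meeting every anchor. Both contain selectors, so all their selectors lie in a single $\Gamma_\omega$. Their selector parts $I_0,J_0$ meet every anchor of that copy. Hence $|K_\Gamma(I_0)\cap K_\Gamma(J_0)|\le\kappa P$. Also, all pool vertices of $I\cup J$ lie in active cells of $\omega$.

All but at most $(\kappa+1/q)|Z|$ points $y$ are covered by an active link $\lambda\notin K_\Gamma(I_0)\cap K_\Gamma(J_0)$. Fix such $y$ and $\lambda$. By Lemma 11(2), pool vertices of $I\cup J$ kill outputs at $y$ only through $\lambda$.

Suppose $\lambda\in K_\Gamma(J_0)\setminus K_\Gamma(I_0)$. Then $I$ has no vertex in the cells of $\lambda$, because it is anticomplete to $J_0$. Every vertex of $I_0$ spares $\lambda$. So $I$ kills nothing at $y$. The case with $I$ and $J$ exchanged is the same.

If $\lambda$ lies in neither set, no selector of $I\cup J$ kills an output at $y$. By Lemma 10, at most $3R$ outputs at $y$ are killed by both $I$ and $J$. Summing over $y$ gives $|K(I)\cap K(J)|\le(\kappa+4/q)Q$.

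**Proof of (C3).** Let $\mu^*(X)\le\varepsilon^*$ and $|B|\le\varepsilon^*Q$. For a cell $\alpha$, let $X_\alpha\subseteq W$ be the trace of $X$ on it. For a link $\lambda$, let $B_\lambda$ be the set of $o\in[R]$ such that $(j,y,o)\in B$ for some $j$ and some $y$ covered by $\lambda$.

Call a link $\lambda$ of direction $s$ *safe* if $|X_{\lambda_j}|\le|W|/(2q)$ for every $j$, and
$$|B_\lambda|/R+\sum_{j=1}^q\operatorname{wt}(\operatorname{Sp}_s(X_{\lambda_j}))\le\eta.$$

Choose a uniform mode, and then a uniform active link $\lambda=(s,x)$. This link is uniform among all links. Hence each $\lambda_j$ is uniform on side $j$ and independent of $s$. We have
$$\sum_j\mathbb E|X_{\lambda_j}|\le2q\varepsilon^*|W|,\qquad \mathbb E|B_\lambda|\le L|B|/|Z|\le Lq\varepsilon^*R.$$
By Markov's inequality and Lemma 9,
$$\Pr(\lambda\text{ is unsafe})\le4q^2\varepsilon^*+\frac{Lq\varepsilon^*+q\theta}{\eta}.$$
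Since $q\theta/\eta=\varepsilon/4$, we can fix $\varepsilon^*\in(0,\varepsilon/4]$, independent of $Q$, so that this is at most $\varepsilon/2$.

The average of $\mu(X\cap\Gamma_\omega)$ over the modes is at most $2\varepsilon^*\le\varepsilon/2$. So some mode $\omega$ has both $\mu(X\cap\Gamma_\omega)\le\varepsilon$ and at most $\varepsilon P$ unsafe active links. By (C3) for $\Gamma$, there is an MIS $I_0$ of $\Gamma_\omega$ that avoids $X$, meets every anchor, and has all unsafe active links in $K_\Gamma(I_0)$.

Call the active links outside $K_\Gamma(I_0)$ *surviving*. They are all safe. The set $I_0$ dominates all other selectors. The pool vertices with no neighbour in $I_0$ are exactly those in cells of surviving links. Also, $I_0$ kills every output at a point not covered by a surviving link.

Let $\lambda$ be a surviving link, of direction $s$. By (H3), $H$ has an MIS that kills $B_\lambda$ and avoids every $\operatorname{Sp}_s(X_{\lambda_j})$. For each of its vertices, choose a preimage outside $\bigcup_jX_{\lambda_j}$. This gives an MIS of $H_s$. Place this same set in all $q$ cells of $\lambda$, and call the result $I_\lambda$. Then $I_\lambda$ is an MIS of the graph induced on these cells. It avoids $X$ and kills every member of $B$ at a point covered by $\lambda$.

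There are no edges between cells of distinct surviving links. Indeed, two such cells are both active in $\omega$. A link containing both would be active, contrary to Lemma 11(1).

Therefore $I_0\cup\bigcup_{\lambda\text{ surviving}}I_\lambda$ is a solution for $(X,B)$, and it meets every anchor. ∎

**Proof of Theorem 5.** Apply Lemma 12 to the controllers of Lemma 6, with $f(P)=2^P$. For large $Q$, this gives controllers with $\kappa=6/q$ and at most
$$f_1(Q)=2^{2^{(\log\log Q)^3}}$$
vertices. Apply Lemma 12 again, with $f=f_1$. For large $Q$,
$$f_1\big(2^{(\log\log Q)^2}\big)=2^{2^{8(\log\log\log Q)^3}}\le\sqrt Q.$$
So the resulting controllers have $\kappa=10/q$ and $O(Q)$ vertices. ∎

## 7. Proofs of Theorems 1 and 2

Take a controller from Theorem 5. A *realization* of it is a graph built as follows.

1. Replace each vertex $v$ by a clique of $1+\lfloor\mu(v)Q\rfloor$ copies, and each edge by a complete bipartite graph. This uses at most $(C+1)Q$ vertices.
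2. Add an independent set consisting of one or more copies of each output.
3. Join the copies of $o$ to the copies of $v$ exactly when $o\in K(v)$.

In a realization, every set $Y$ of at most $\varepsilon Q$ vertices is avoided by an MIS that contains a copy of a vertex from each anchor. To see this, let $X$ consist of the vertices whose copies all lie in $Y$, and let $B$ consist of the outputs with a copy in $Y$. Then $\mu(X)\le\varepsilon$ and $|B|\le\varepsilon Q$. Take a solution $I$ from (C3). Choose a copy outside $Y$ of each vertex of $I$, and add all copies of the outputs outside $K(I)$. This is the required MIS.

**Proof of Theorem 1.** Choose $q$ with $20/q\le(1-c)/2$. Let $Q$ be the largest power of two with $(C+1)Q\le(1-c)n/2$, so that $Q=\Omega(n)$.

Form a realization on exactly $n$ vertices, distributing the output copies as evenly as possible. There are $n'\ge(1+c)n/2\ge Q$ output copies, and each output has at most $2n'/Q$ of them. An MIS contains all copies of every output that its other vertices do not kill. By (C1), its size is at least $n'-(20/q)n'\ge cn$. As shown above, no set of at most $\varepsilon Q=\Omega(n)$ vertices meets every MIS. ∎

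**Proof of Theorem 2.** Take $q=32$ and a realization with one copy of each output. For each $i\in[q]$, add a set $O_i$ of $Q$ new vertices, adjacent exactly to the copies of vertices of $M_i$. The resulting graph $G_0$ has $N$ vertices, where $Q\le N=O(Q)$.

Every set of at most $\varepsilon Q$ vertices is still avoided by an MIS, because the MIS constructed above dominates every $O_i$.

Let $G$ be the bipartite graph on $V(G_0)\times\{0,1\}$ in which $(v,0)$ is adjacent to $(w,1)$ when $vw\in E(G_0)$. If $I$ is an MIS of $G_0$, then $I\times\{0,1\}$ is an MIS of $G$. So every set of at most $\varepsilon Q$ vertices of $G$ is avoided by an MIS meeting both sides.

Now take any MIS of $G$. Let $I$ and $J$ be the sets of controller vertices with a copy in it on sides 0 and 1 respectively. These sets are anticomplete. If one of them misses an anchor $M_i$, the MIS contains the whole copy of $O_i$ on the opposite side. Otherwise, by (C2), at least $Q/2$ outputs lie outside $K(I)\cap K(J)$, and the MIS contains a copy of each. In both cases it has at least $Q/2$ vertices.

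Choose an absolute constant $\gamma>0$ with $\gamma N\le\min(\varepsilon,1/2)Q$ for all admissible $Q$. Given $k$, take the least admissible $Q\ge k/\gamma$. ∎

## 8. Transversals containing almost all vertices

**Proposition 13.** For every $\delta>0$ there is $A_\delta$ such that the following holds. Let $0<c\le1$, and let $G$ be a graph from Theorem 2, with sides of size $N$. Then for some integer $T\le A_\delta c^{-2-\delta}$ there is a graph $F$ on $TN$ vertices in which every MIS has at least $\gamma N$ vertices, and every set of at least $cTN$ vertices contains an MIS of $F$.

*Proof.* Put
$$r=\lceil64/(\gamma c)\rceil,\qquad D=\lceil16\gamma^{-1}\ln(4e/c)\rceil.$$

**Step 1: a triangle-free geometry.** Let $d=\lceil\sqrt{\log r}\rceil+2$ and $h=\lceil(dr)^{1/(d-2)}\rceil$. The vectors in $\{0,\dots,h-1\}^d$ have at most $dh^2$ different Euclidean norms. So there is a set $A$ of $r$ such vectors with equal norm.

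The *points* are the pairs $(x,a)\in(\mathbb Z_{Dh})^d\times A$. For $0\le i<D$ and $y\in(\mathbb Z_{Dh})^d$, the set $\{(x,a):x+ia=y\}$ is a *line* of slope $i$. Each line has $r$ points, and each point lies on $D$ lines. Since $D=O(\log r)$, the number of points is
$$T=(Dh)^dr=r^{2+o(1)}\le A_\delta c^{-2-\delta}.$$
There are $DT/r$ lines.

Distinct lines of equal slope are disjoint. Lines of slopes $i\ne j$ share at most one point, because $(i-j)(a-a')\equiv0\pmod{Dh}$ forces $a=a'$.

Suppose three lines meet pairwise in three distinct points. Their slopes are distinct, say $i<j<l$. The second coordinates $a,a',a''$ of the three points, suitably ordered, satisfy
$$(j-i)a+(l-j)a'\equiv(l-i)a''\pmod{Dh}.$$
Both sides have coordinates in $[0,Dh)$, so they are equal over the integers. Strict convexity of the Euclidean ball gives $a=a'=a''$. But distinct points on a line have distinct second coordinates, a contradiction. Consequently, every set of pairwise collinear points lies on one line.

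**Step 2: splitting the lines.** We find signs $\sigma(p,\ell)\in\{\pm1\}$, one for each incident point and line, with the following property. For any weights $u_p\in[0,1]$ with total $u\ge cT$, put $w_\pm(\ell)=\sum_{p\in\ell:\,\sigma(p,\ell)=\pm1}u_p$. Then
$$\sum_\ell\min(w_+(\ell),w_-(\ell))\ge Du/8.\tag{1}$$

Choose the signs independently and uniformly. For a fixed vector of signs $(y_\ell)$, call $p$ *exceptional* if $\sum_{\ell\ni p}y_\ell\sigma(p,\ell)>D/2$. The points are exceptional independently, each with probability at most $e^{-D/8}$. So the probability of at least $cT/4$ exceptional points is at most
$$\big((4e/c)e^{-D/8}\big)^{\lceil cT/4\rceil}\le e^{-DcT/64}.$$
There are $2^{DT/r}\le2^{DcT/64}$ vectors $(y_\ell)$. We can therefore fix $\sigma$ so that every such vector has fewer than $cT/4$ exceptional points.

Take $y_\ell$ to be the sign of $w_+(\ell)-w_-(\ell)$, breaking ties arbitrarily. Then
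$$\sum_\ell|w_+(\ell)-w_-(\ell)|=\sum_pu_p\sum_{\ell\ni p}y_\ell\sigma(p,\ell)\le Du/2+DcT/4\le3Du/4.$$
Since $\sum_\ell(w_+(\ell)+w_-(\ell))=Du$, this proves (1).

**Step 3: the graph.** Label the sides of $G$ by $\pm1$. For each point $p$, take an independent set $F_p$ of $N$ vertices. For each line $\ell\ni p$, independently choose a uniform bijection from $F_p$ to side $\sigma(p,\ell)$ of $G$. These bijections combine into maps
$$\pi_\ell:\bigcup_{p\in\ell}F_p\to V(G).$$
If $p,p'$ are not collinear, join $F_p$ and $F_{p'}$ completely. If they are distinct points of a line $\ell$, join $v\in F_p$ to $v'\in F_{p'}$ when $\pi_\ell(v)$ and $\pi_\ell(v')$ are equal or adjacent in $G$. This defines $F$.

By Step 1, every MIS $M$ of $F$ lies over some line $\ell$. Its image $\pi_\ell(M)$ is independent. By maximality of $M$, each vertex in the range of $\pi_\ell$ lies in $\pi_\ell(M)$ or has a neighbour there. If both signs occur on $\ell$, then $\pi_\ell(M)$ is an MIS of $G$. Otherwise it is a whole side of $G$. In either case $|M|\ge\gamma N$.

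Conversely, let $I$ be an MIS of $G$ meeting both sides, and suppose $M$ consists of one $\pi_\ell$-preimage of each vertex of $I$. Then $M$ is independent and dominates all other vertices over $\ell$. It meets $F_p$ for at least two points $p\in\ell$. A point outside $\ell$ is collinear with at most one of them, so $M$ also dominates every vertex not over $\ell$. Thus $M$ is an MIS of $F$.

Call $\ell$ *good* for $U\subseteq V(F)$ if the image under $\pi_\ell$ of the part of $U$ over $\ell$ omits at most $\gamma N$ vertices of $G$. By Theorem 2 and the previous paragraph, a set with a good line contains an MIS of $F$.

**Step 4: every large set has a good line.** Fix $U$ of size $b=\lceil cTN\rceil$, and put $u_p=|U\cap F_p|/N$. These weights have total $b/N\ge cT$.

Let $Y\subseteq V(G)$ have parts $Y_+,Y_-$ on the two sides. The image of $U$ under $\pi_\ell$ avoids $Y$ with probability at most
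$$\exp\big(-w_+(\ell)|Y_+|-w_-(\ell)|Y_-|\big).$$
So $\ell$ fails to be good with probability at most $4^N\exp\big(-\gamma N\min(w_+(\ell),w_-(\ell))\big)$.

These events are independent for different lines. By (1), the probability that $U$ has no good line is at most
$$4^{NDT/r}e^{-\gamma Db/8}\le e^{\gamma Db/32-\gamma Db/8}.$$
There are at most $(e/c)^b\le e^{\gamma Db/16}$ choices of $U$. The total failure probability is at most $e^{-\gamma Db/32}<1$. ∎

**Proof of Theorem 3.** Take $G$ from Theorem 2 for the given $k$, and put
$$c=(A_\delta C_0k/n)^{1/(2+\delta)}.$$
If $c>1$, then $n/k$ is bounded in terms of $\delta$, and $K_n$ satisfies the theorem for large enough $C_\delta$.

Otherwise Proposition 13 gives a graph $F$ on $TN\le n$ vertices. Replace its vertices by nonempty cliques of size at most $2n/(TN)$, and its edges by complete bipartite graphs, to obtain exactly $n$ vertices. Every MIS still has at least $\gamma N\ge k$ vertices. Every set of at least $2cn$ vertices meets at least $cTN$ of these cliques, and so contains an MIS.

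The complement of this graph therefore has all maximal cliques of size at least $k$, and satisfies $\tau>n-2cn$. Since $1/(2+\delta)\ge1/2-\delta$, we have $2cn\le C_\delta(n/k)^\delta\sqrt{kn}$. ∎

**Proof of Corollary 4.** Apply Theorem 3 with $\delta'$ defined by $1/2-\delta'=1/(2+\delta)$. For a suitable $a_\delta\in(0,1)$, it gives $\tau\ge(1-c)n$ whenever $2\le k\le a_\delta c^{2+\delta}n$. This proves the lower bound.

For the upper bound we follow [8]. Suppose all maximal cliques have at least $k=\lfloor c^2n+c\rfloor+2$ vertices. It suffices to find more than $cn$ vertices containing no maximal clique. If some vertex has degree greater than $cn$, take its neighbourhood. Otherwise, properly colour the graph with at most $cn+1$ colours. The $k-1$ largest colour classes together contain no maximal clique, and they have at least $(k-1)n/(cn+1)>cn$ vertices. ∎
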